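\documentclass[leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\hh}{\hat h}
\newcommand{\pp}{\mathfrak p}
\newcommand{\calO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calX}{\mathcal X}
\newcommand{\calT}{\mathcal T}
\newcommand{\calK}{\mathcal K}
\newcommand{\rk}{\operatorname{rk}}
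\newcommand{\Afl}{A^{[>d]}_{\mathrm{fl}}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\begin{document}

\title[The Bogomolov Form of Pink's Conjecture]{On Points Close to Subgroup Schemes and the Bogomolov Form of Pink's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a generating subvariety of an abelian scheme over $\Qb$. We show that the points of $X$ of bounded height which are close, for the N\'eron--Tate height, to a flat subgroup scheme of codimension greater than $\dim X$ are not Zariski dense. This holds for every $X$ if the family has a dense set of CM fibers, and over every base if the generic fiber of $X$ lies in no proper coset. The height bound can be dropped when $X$ is geometrically non-degenerate.

As applications, we obtain Zhang's conjecture on regulators for families over Shimura curves with endomorphism ring $\ZZ$, and a small-point version of the relative Manin--Mumford conjecture of Gu and Huang for Shimura families of semi-abelian varieties.
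\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

This article is about the following question.

\begin{question}\label{question}
Let $X$ be a subvariety of dimension $d$ which generates a family of abelian varieties over $\Qb$. Can a generic sequence of points of $X$ come arbitrarily close, in N\'eron--Tate height, to subgroups of codimension greater than $d$?
\end{question}

For points lying exactly on such subgroups, a negative answer is Pink's conjecture \cite[Conjecture 6.1]{Pink}. Its semi-abelian version fails because of Ribet sections \cite{BE}, and Gu and Huang \cite[\S7]{GH} corrected it by classifying the special subvarieties of the universal semi-abelian scheme. The case of torsion points is now a theorem of Gao and Habegger \cite{GaoHab} for abelian schemes and of Nguyen-Dang \cite{ND} for semi-abelian schemes. For flat subgroup schemes, curves were treated by Barroero and Capuano \cite{BC}; see \cite{BCGT} for higher dimension. The case of a single abelian variety is the subject of \cite{OAI}.

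Much less is available for approximate intersections. Already for finite subgroups, Question~\ref{question} is the \textbf{relative Bogomolov conjecture} \cite[Conjecture 1.2]{DGH2}. Over a point it is the theorem of Ullmo and Zhang \cite{Ullmo,Zhang}. For products of elliptic families it is due to DeMarco and Mavraki \cite{DM1} and to K\"uhne \cite{Kuhne}, whose arguments use the product structure. Subgroups of positive dimension bring a further difficulty: they accumulate at irrational subspaces, which do not define algebraic quotients. They have been handled for curves in tori and in powers of an elliptic curve \cite{Hab1,Viada}, and for curves in powers of an elliptic surface \cite{DM2}. Zhang's conjecture on regulators of specializations \cite[\S4]{ZhangICM} is a question of this kind for powers of a simple family.

\subsection{Main Results}

Let $S$ be a smooth irreducible quasi-projective variety over $\Qb$, and let $\pi:A\to S$ be an abelian scheme of relative dimension $g$. Fix a symmetric relatively ample line bundle $L$, with fiberwise N\'eron--Tate height $\hh$, and a Weil height $h\geq1$ attached to a projective embedding of $A$. After a finite base change we assume that $\Lambda=\operatorname{End}(A/S)$ is the endomorphism ring of the geometric generic fiber. Put
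\[
 \Afl:=\{y\in A(\Qb):\ \alpha y=0\text{ for some }\alpha\in\Lambda\text{ with }\dim(\alpha A/S)>d\}.
\]
This is the union of the flat subgroup schemes of codimension greater than $d$.

Let $X\subseteq A$ be an irreducible closed subvariety of dimension $d$ dominating $S$. For an abelian subscheme $B\subseteq A$ of relative dimension $g_B$, choose a polarization and a level structure on $A/B$. Let $X_B$ be the closure of the image of $X$ in the corresponding universal abelian variety, and let $S_B$ be the closure of the image of $S$ in the moduli space. The following notions do not depend on the choices.

\begin{definition}
We say that $X$ is
\begin{enumerate}
\item \textbf{generating} if no nonzero element of $\Lambda$ kills $X$;
\item \textbf{geometrically non-degenerate} if $\dim X_B\geq\min(d,g-g_B)$ for all $B$;
\item \textbf{admissible} if for every $B\neq A$ either $\dim X_B>\dim S_B$, or $S_B$ is a special subvariety, or $S_B$ is a point.
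\end{enumerate}
\end{definition}

Condition (2) is the relative form of the condition used by R\'emond \cite{Remond}. Condition (3) holds in three basic situations.
\begin{itemize}
\item \emph{The CM fibers of $A$ are Zariski dense.} Every $S_B$ is then special by the Andr\'e--Oort theorem \cite{Tsimerman}, so every $X$ is admissible. This covers every Kuga family and its pullback by any dominant map.
\item \emph{No component of the geometric generic fiber of $X$ lies in a translate of a proper abelian subvariety.} Here $A\to S$ is arbitrary.
\item \emph{The family $A$ is isotrivial.}
\end{itemize}

\begin{theorem}\label{thm_main}
Let $X$ be generating and admissible.
\begin{enumerate}
\item For every $H\geq1$ there is $\varepsilon>0$ such that the set
\[
 \{x\in X(\Qb):\ h(x)\leq H,\ x=y+z,\ y\in\Afl,\ \hh(z)\leq\varepsilon\}
\]
is not Zariski dense in $X$.
\item If $X$ is geometrically non-degenerate, there is $\varepsilon>0$ such that the set
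\[
 \{x\in X(\Qb):\ x=y+z,\ y\in\Afl,\ \hh(z)\leq\varepsilon h(x)\}
\]
is not Zariski dense in $X$.
\end{enumerate}
\end{theorem}

The codimension is the one in Pink's conjecture. It cannot be lowered to $d$, as any non-torsion section of a non-isotrivial elliptic surface shows.

We deduce Theorem~\ref{thm_main} from a statement with real coefficients. Put $E=\Lambda\otimes\RR$, with Rosati involution $\dagger$. A \textbf{projector} is an element $e=e^2=e^\dagger$ of $E$. It acts on each $A_s(\Qb)\otimes\RR$ and on the local system $V=H_1(A_s,\RR)$, and we put $\rk e=\frac12\dim eV$. Let $b$ be the Betti map, defined locally on $A(\CC)$ with values in $V$. A sequence $x_n\in X(\Qb)$ is \textbf{$e$-small} if it is generic in $X$, the heights $h(x_n)$ are bounded, and $\hh(ex_n)\to0$.

\begin{theorem}\label{thm_real}
Let $X$ be generating and admissible, and let $e$ be a projector. If $X$ carries an $e$-small sequence, then the map $e\circ b$ from $X(\CC)$ to $eV$ is generically a submersion. In particular $d\geq\rk e$.
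\end{theorem}

\begin{remark}
These results do not settle Question~\ref{question} or Pink's conjecture in full. We do not treat subgroups that exist only in special fibers, points of unbounded height on degenerate subvarieties, or multisections over a non-special base of positive dimension.
\end{remark}

\subsection{Regulators and Small Points}

Zhang conjectured that the regulator of independent sections of a simple family over a curve, with $g\geq2$, stays away from zero outside a finite set. We prove this in the following case, which includes Mumford's families of abelian fourfolds \cite{Mumford} over any cover of their base.

\begin{corollary}\label{cor_zhang}
Suppose that $S$ is a curve with infinitely many CM fibers, that $\Lambda=\ZZ$, and that $g\geq2$. Let $\sigma_1,\dots,\sigma_n$ be linearly independent sections. Then there is $\varepsilon>0$ such that, for all but finitely many $s\in S(\Qb)$,
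\[
 \det\bigl(\langle\sigma_i(s),\sigma_j(s)\rangle\bigr)\geq\varepsilon\,h(0_s)^n .
\]
\end{corollary}

For a semi-abelian scheme we use the canonical height of \cite[\S1.2]{ND}, which is the sum of an abelian and a toric term.

\begin{corollary}\label{cor_ribet}
Let $G\to S$ be an extension of $A$ by a torus of rank $n$, and let $Z\subseteq G$ be an irreducible subvariety dominating $S$ whose image in $A$ has admissible closure. If $Z$ carries a generic sequence of canonical height tending to zero, then either $\dim Z\geq g+n$, or after a finite base change a component of $Z$ lies in a proper subvariety of Ribet type in the sense of \cite{GH}.
\end{corollary}

\subsection{Structure of the Article}

Section~\ref{sec2} collects what we need about heights and Betti maps with real coefficients. Section~\ref{sec3} describes a minimal counterexample $X$ to Theorem~\ref{thm_real}. In Section~\ref{sec4} we view $X$ as a multisection and construct arbitrarily many multisections which carry $e$-small sequences and share one reduction modulo a prime $\pp$. They come either from translations of auxiliary coordinates or from Hecke correspondences lifting Frobenius.

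Section~\ref{sec5} shows that this is impossible. Multiplication by a large power $N$ of $p$ brings these multisections within $\pp$-adic distance $O(1/N)$ of each other. Over $\CC$ they stay separated at a scale polynomial in $1/N$, with an exponent independent of their number. An auxiliary section then violates the product formula. Section~\ref{sec6} deduces the other results.

The use of Frobenius congruences to bound heights from below goes back to Dobrowolski \cite{Dob} and to Amoroso and David \cite{AD}. That special subvarieties are stable under the canonical lift of Frobenius is a phenomenon studied by Noot and Moonen \cite{Noot,Moonen}. The passage to real homomorphisms by compactness follows R\'emond and Habegger \cite{Remond,Hab2}.

\section{Heights and Betti Maps with Real Coefficients}\label{sec2}

Our statements are unaffected by shrinking $S$, by isogenies, and by finite base change, where $X$ is replaced by a dominating component. So we may assume that $A$ has a level-$3$ structure and that $L$ is rigidified and induces a multiple of a principal polarization. We write $|\cdot|$ both for the Hodge norm on $V$ and for the operator norm on $E$. Since $\dagger$ is also the adjoint for the N\'eron--Tate pairing, $\hh(\alpha x)\leq|\alpha|^2\hh(x)$ for $\alpha\in E$. Moreover $\hh\ll h$ by \cite{Silverman}. We put $\beta=e\circ b$.

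\subsection{Adelic Line Bundles}

We use the following results of Yuan and Zhang \cite[Chapters 5 and 6]{YZ}. A positive definite symmetric $q\in\Lambda\otimes\QQ$ defines a nef adelic $\QQ$-line bundle $\overline L_q$ on $A$, with geometric part $L_q$. Its height is $\langle qx,x\rangle$, and its curvature $\omega_q$ is the $(1,1)$-form of the metric $\langle q\,db,db\rangle$. For a subvariety $Y$ of dimension $d$ one has $L_q^d\cdot Y=\int_{Y(\CC)}\omega_q^d$. The Hilbert--Samuel formula and Siu's inequality hold for nef adelic line bundles, both geometrically and arithmetically.

Intersection numbers are polynomial in $q$, so they extend to real $q$. We put
\[
 \deg_eY:=L_e^d\cdot Y ,
\]
and use the same notation in positive characteristic. In characteristic zero, $\deg_eY>0$ if and only if $\beta|_Y$ is generically an immersion.

\begin{lemma}\label{lem_height}
If $\deg_eX>0$, there are $c,C>0$ such that $\hh(ex)\geq c\,h(x)-C$ on a dense open subset of $X$.
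\end{lemma}
\begin{proof}
This is the height inequality of \cite{DGH1} with real coefficients. Let $\mathcal H$ be the ample bundle defining $h$, and choose a rational positive definite $q$ with $e\leq q\leq e+\eta$. By Siu's inequality, $L_q-2c\mathcal H$ is big on $X$ for some $c>0$ independent of the small number $\eta$. Hence $\langle qx,x\rangle\geq2c\,h(x)-C$ on a dense open set. It remains to note that $\langle qx,x\rangle\leq\hh(ex)+O(\eta)h(x)$.
\end{proof}

Let everything be defined over a number field $K$. Spread $A$ out to an abelian scheme $\calA$ over a smooth affine model of $S$ over an open part of $\operatorname{Spec}\calO_K$, and let $\calX$ be the closure of $X$.

\begin{lemma}\label{lem_atom}
\begin{enumerate}
\item $\deg_e\calX_\pp\to\deg_eX$ as the norm of $\pp$ tends to infinity.
\item Let $Y\subseteq A$ be a geometrically irreducible $K$-subvariety of dimension $d$, with $\deg_eY>0$ and with an $e$-small sequence $(y_n)$. Suppose that a point $\xi$ of the Berkovich space $Y_\pp^{\mathrm{an}}$ reduces to the generic point of a $d$-dimensional subvariety $W\subseteq\calA_\pp$. Then every neighborhood of $\xi$ contains a proportion at least $\deg_eW/\deg_eY-o(1)$ of the conjugates of $y_n$. In particular $\deg_eY\geq\deg_eW$.
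\end{enumerate}
\end{lemma}
\begin{proof}
For rational positive definite $q$, the bundle $\overline L_q$ is the limit of nef model bundles $4^{-j}[2^j]^*\mathcal H_q$ with $\mathcal H_q$ ample. Two terms of index at least $j$ differ by at most $O(4^{-j})$ times a fixed divisor supported outside $\calA$.

(1) For almost all $\pp$ these inequalities restrict to the closure of $\calX_\pp$, where intersection numbers of nef bundles are at most their generic values. So $L_q^d\cdot\calX_\pp$ is within $O(4^{-j})$ of the degree for the $j$-th model, uniformly in $\pp$. For fixed $j$, that degree equals the generic one for almost all $\pp$. This proves the claim for $q$, and polynomial interpolation gives it for $e$.

(2) The Chambert-Loir measure of the $j$-th model gives $\xi$ a mass at least the degree of that model on $W$. Passing to the weak limit, $c_1(\overline L_q|_Y)_\pp^d$ gives $\xi$ a mass at least $L_q^d\cdot W$.

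Let $0\leq f\leq1$ be a model function supported in the given neighborhood, with $f(\xi)=1$, and let $f(y_n)$ be its average over the conjugates of $y_n$. Take $e\leq q\leq e+\eta$. Apply the arithmetic Siu inequality to the twist of $\overline L_q$ by $tf$, as in the proof of the equidistribution theorem. Since $\overline L_q^{d+1}\cdot Y\geq0$ and $\limsup\langle qy_n,y_n\rangle=O(\eta)$, it gives
\[
 O(\eta)+t\liminf f(y_n)\ \geq\ t\,\frac{L_q^d\cdot W}{L_q^d\cdot Y}-O(t^2).
\]
The last error term is made of intersection numbers, so it is uniform in $q$. Let $\eta\to0$ and then $t\to0$.
\end{proof}

\subsection{Fibers of the Betti Map}

We use Gao's Ax--Schanuel theorem \cite{GaoAS} in its weak form. Let $\widetilde Z$ be an irreducible analytic germ in the uniformizing space of the universal abelian variety, let $Z$ be its image, and let $F$ be the smallest weakly special subvariety containing $Z$. Then
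\begin{equation}\label{eq_AS}
 \dim\widetilde Z^{\mathrm{Zar}}+\dim Z^{\mathrm{Zar}}\geq\dim\widetilde Z+\dim F .
\end{equation}
The next lemma adapts the argument of \cite{GaoBetti} to real quotients. Write $J_s$ for the complex structure on $V$ at $s$, and $V_B\subseteq V$ for the homology of $B$.

\begin{lemma}\label{lem_AS}
Suppose that $X$ is generically finite over $X_0$. Let $W\subseteq V$ be a real subspace stable under the connected algebraic monodromy group and under all $J_s$. Suppose that $b_W:=b\bmod W$ has generic real rank $2(d-f)$ on $X$, with $f>0$. Then there is an abelian subscheme $B\neq0$ with the following properties, where $V_B'$ is the image of $V_B$ in $V/W$.
\begin{enumerate}
\item $V'_B$ lies in the image of $db_W$ at a general point of $X$.
\item $\dim X_B\leq d-f-\frac12\dim V_B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may work on $X_0$. Choose a point where $b_W$ has maximal rank, which is Hodge generic in $X_0$, and which is general for each of the countably many Shimura quotients of the special closure of $X_0$. The fiber of $b_W$ through it is a complex germ $\widetilde Z$ of dimension $f$.

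By \cite[\S5]{GaoBetti}, the corresponding $F$ is a component of a fiber of the quotient by a normal subgroup. The unipotent radical of this subgroup is the homology of an abelian subscheme $B$, and its reductive part acts trivially on $V/V_B$. Thus $F$ is contracted by the classifying map of $A/B$, and the Betti coordinates on $F$ fill a coset of $V_B$. If $B=0$ then $F$ is a point, so $B\neq0$.

In the uniformization of $F$, the locus where $b_W$ is constant is complex algebraic of codimension $c=\frac12\dim V_B'$, and it contains $\widetilde Z$. So \eqref{eq_AS} shows that $X_0\cap F$ has dimension at least $f+c$ at our point. This gives (2). On the tangent space of $X_0\cap F$, the map $db_W$ has kernel of complex dimension at most $f$ and takes values in $V'_B$. It is therefore onto $V_B'$. One $B$ works on a set of positive measure, and (1) follows by analyticity.
\end{proof}

\section{A Minimal Counterexample}\label{sec3}

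\begin{definition}
A subvariety $Y\subseteq A$ is \textbf{non-cylindrical} if $\beta|_Y$ is generically an immersion and no nonzero vector of $eV$ is tangent to $\beta(Y)$ at all points of an open subset.
\end{definition}

\begin{proposition}\label{prop_min}
If Theorem~\ref{thm_real} is false, it has a counterexample in which $S$ is locally closed in the Siegel moduli space, $d\geq1$, and:
\begin{enumerate}
\item $\ker e$ contains $V_B$ for no abelian subscheme $B\neq0$;
\item $X$ is non-cylindrical;
\item either $d>\dim S$, or $d=\dim S$ and $S$ is open in a special subvariety.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a counterexample with $\rk e$ minimal, and then with $g$ minimal. If $V_B\subseteq\ker e$, the counterexample descends to $A/B$. This proves (1). We may also replace $X$ and $S$ by open parts of $X_0$ and $S_0$.

Suppose that $X$ is a point $x$. Then $ex=0$ in $A(\Qb)\otimes\RR$. The annihilator of $x$ in $E$ is defined over $\QQ$, so it is zero because $x$ is generating. Hence $e=0$, which gives no counterexample. So $d\geq1$, and (3) follows from admissibility.

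Let $U\subseteq eV$ be the intersection of the images of $d\beta$ over a small open set of $X(\CC)$ where $\beta$ has maximal rank. By analytic continuation, $U$ is stable under the connected monodromy group $\mathbf M$. The $J_s$ normalize $\mathbf M$ and are conjugate under $\mathbf M(\RR)^+$ \cite{Andre}, so $J_sU$ does not depend on $s$. Each image of $d\beta$ is stable under its own $J_s$, and therefore $J_sU=U$.

If (2) fails, Lemma~\ref{lem_AS} applies to $W=\ker e\oplus U$. It gives $B\neq0$ such that $eV_B$ lies in the image of $d\beta$ at a general point, and $eV_B\neq0$ by (1). The orthogonal projection $e'$ onto the complement of $eV_B$ in $eV$ belongs to $E$. An $e$-small sequence is $e'$-small, and $e'\circ b$ is not generically a submersion. This contradicts the minimality of $\rk e$.
\end{proof}

Where $\beta|_Y$ is an immersion, let $\gamma_j(y)$ be the $j$-jet at the origin of the submanifold $\beta(Y)-\beta(y)$ of $eV$.

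\begin{lemma}\label{lem_jets}
If $Y$ is non-cylindrical of dimension $d$, then $\gamma_{2d}$ is generically an immersion.
\end{lemma}
\begin{proof}
Write $\beta(Y)$ locally as the graph of an analytic map. Then $\gamma_j$ lists its derivatives of orders $1,\dots,j$. If the lemma fails, $\gamma_j$ and $\gamma_{j+1}$ have the same generic rank, less than $2d$, for some $j$. So $\gamma_{j+1}$ is locally a function of $\gamma_j$, and by differentiation so are all higher jets. Along a curve in a fiber of $\gamma_j$, the germs of $\beta(Y)$ are then translates of each other. A tangent vector to that curve is tangent to $\beta(Y)$ at all nearby points, a contradiction.
\end{proof}

\section{A Minimal Counterexample Has Many Lifts}\label{sec4}

Fix a counterexample as in Proposition~\ref{prop_min}, and put $l=d-\dim S$. Choose a transcendence basis $t_1,\dots,t_l$ of $\Qb(X)$ over $\Qb(S)$. Replace $A$ by its pullback to $T=S\times\mathbb A^l$, and $X$ by the graph of $(t_1,\dots,t_l)$. Now $\dim T=d$. A \textbf{multisection} is an irreducible subvariety of $A$ which is dominant and generically finite over $T$.

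Shrink $T$ so that it is affine and $X\to T$ is finite \'etale. Spread out to $\calX\subseteq\calA\to\calT$, with $\calX\to\calT$ finite \'etale and with smooth, geometrically irreducible fibers over an open part of $\operatorname{Spec}\calO_K$.

\begin{proposition}\label{prop_lifts}
After enlarging $K$, there are a prime $\pp\mid p$ with $\deg_e\calX_\pp>0$ and a constant $C_1$ with the following property. For every $r\geq1$ there are an integer $M\geq1$ and distinct geometrically irreducible multisections $Y_1,\dots,Y_r$ over $K$ such that:
\begin{enumerate}
\item each $Y_i$ is non-cylindrical and carries an $e$-small sequence;
\item $\deg_eY_i\leq C_1M^{2d}$;
\item some point $\xi_i\in(Y_i)_\pp^{\mathrm{an}}$ reduces to the generic point of $[M]\calX_\pp$;
\item two distinct local branches of $\bigcup Y_i$ over an open subset of $T(\CC)$ never have the same differential $d\beta$.
\end{enumerate}
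\end{proposition}

We first weaken (4). Let $A_{\mathrm c}$ be the constant part of $A$. It suffices to obtain (1)--(3) together with
\begin{equation}\label{eq_distinct}
 [n]Y_i\neq[n]Y_j+a\qquad(i\neq j,\ n\geq1,\ a\in A_{\mathrm c}(\Qb)).
\end{equation}
Indeed, suppose that two branches have the same $d\beta$. Their difference is a section $\tau$ over a finite cover of an open part of $T$, and its class in $H^1(\pi_1,V)$ is killed by $e$. This class is rational, so its annihilator is $E\alpha$ for some $\alpha\in\Lambda$. Then $\ker\alpha\subseteq\ker e$, and $\alpha$ is an isogeny by Proposition~\ref{prop_min}(1). So the class vanishes. By the theorem of the fixed part, a multiple $n\tau$ is a constant $a\in A_{\mathrm c}(\Qb)$.

By \eqref{eq_distinct} the two branches belong to the same $Y_i$. Then $[n]Y_i$ is stable under translation by $a$, so $a$ and $\tau$ are torsion. Only finitely many such differences occur. Multiplying all the $Y_i$, and $M$, by a common multiple of their orders gives (4) and preserves (1)--(3).

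\subsection{The Case $l>0$: Translations}

Choose $\pp$ by Lemma~\ref{lem_atom}(1), take $M=1$, and let $Y_i$ be the image of $X$ under $t_1\mapsto t_1+ip$. Properties (1) and (2) are clear. For (3), take the image of the point of $X_\pp^{\mathrm{an}}$ defined by $\calX_\pp$.

If \eqref{eq_distinct} fails, the closure of $[n]X$ is stable under an element $(a,(i-j)p)$ of $A_{\mathrm c}\times\mathbb G_a$. The algebraic group generated by this element contains $0\times\mathbb G_a$. Since $\beta$ is constant along the orbits of $\mathbb G_a$, this contradicts $\deg_eX>0$.

\subsection{The Case $l=0$: Hecke Correspondences}

Here $T$ is open in a special subvariety, with generic Mumford--Tate group $\mathbf G$ and Hermitian domain $\mathcal D$. We take $\calT$ inside the integral Siegel moduli space.

\step{Step 1: the prime.} Choose $x_0\in X$ above a CM point $s_0$. Enlarge $K$ so that $x_0$ is rational, $K$ contains the Galois closures of the CM fields of $A_{s_0}$, and the Galois representation of $A_{s_0}$ takes values in its Mumford--Tate group. Take a large prime $p$ which splits completely in $K$, and $\pp\mid p$; then $\deg_e\calX_\pp>0$.

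By the theory of complex multiplication, $A_{s_0}$ has ordinary reduction at $\pp$, and Frobenius lifts to an endomorphism $\varpi$. Its kernel is the canonical subgroup $A_{s_0}[p]^0$, it satisfies $\varpi\varpi^\dagger=p$, and it fixes the level structure. Moreover $\varpi\in\mathbf G(\QQ)$, and its slope cocharacter is a conjugate of the Hodge cocharacter. Hence $\operatorname{Ad}\varpi$ is semisimple on $\operatorname{Lie}\mathbf G$, with $d$ eigenvalues of valuation $1$, with $d$ of valuation $-1$, and with all others units.

\step{Step 2: the correspondences.} Consider the space of isogenies $\varphi:A'\to A''$ of principally polarized abelian varieties with multiplier $p^i$ which respect the level structures. In characteristic zero it is finite \'etale over the Siegel space, both by the source and by the target. Let $\mathcal C_i$ be the component through $\varpi^i$ of the preimage of $\overline T$ under the source map.

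Over $\CC$, it is the image of $\mathcal D$ under $z\mapsto(\varpi^i:A_z\to A_{\varpi^iz})$. Thus the target map also sends $\mathcal C_i$ onto $\overline T$, and the isogenies in $\mathcal C_i$ commute with $\Lambda$. The two maps pull the invariant volume back to the same form, so they have the same degree $n_i$. This degree is the size of the monodromy orbit of $\ker\varpi^i$. Therefore
\begin{equation}\label{eq_degree}
 n_i\ll[\mathbf G(\ZZ_p):\mathbf G(\ZZ_p)\cap\varpi^{-i}\mathbf G(\ZZ_p)\varpi^i]\ll p^{id},
\end{equation}
uniformly in $i$. The second bound follows from Step 1 on passing to the Lie algebra.

\step{Step 3: the lift of Frobenius.} On the formal ordinary locus of the Siegel space, the quotient by the canonical subgroup defines a lift $\Phi$ of Frobenius. It comes with isogenies $\varphi_s^{(i)}:A_s\to A_{\Phi^i(s)}$ which reduce to the $i$-th relative Frobenius. The points of $T_\pp^{\mathrm{an}}$ reducing to ordinary points of $\calT_\pp$ form a smooth connected affinoid. Over it, $s\mapsto\varphi^{(i)}_s$ is a section of the source map passing through $\varpi^i$, so it takes values in $\mathcal C_i$. Consequently $\Phi$ preserves this affinoid. Since $\calX\to\calT$ is \'etale, $\Phi$ lifts to a lift of Frobenius on the corresponding part of $X_\pp^{\mathrm{an}}$, and this lift fixes $x_0$.

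Form $\mathcal C_i\times_TX$ using the target map, and let $Z_i$ be its component through the smooth rational point $(\varpi^i,x_0)$. It is geometrically irreducible and contains all the points $(\varphi^{(i)}_{\pi(x)},\Phi^i(x))$.

\step{Step 4: the multisections.} Put $M=p^r$. For $1\leq i\leq r$, let $Y_i$ be the closure of the image of the rational map
\[
 Z_i\dashrightarrow A,\qquad(\varphi,x)\longmapsto p^{r-i}\varphi^\vee(x).
\]
The dual isogeny $\varphi^\vee$ commutes with $e$, acts linearly on Betti coordinates, and multiplies $\hh$ and $\omega_e$ by $p^i$. This gives (1). Together with \eqref{eq_degree} it also gives
\[
 \deg_eY_i\leq p^{2d(r-i)}p^{id}n_i\deg_eX\leq C_1M^{2d},
\]
which is (2). At $(\varphi^{(i)}_{\pi(x)},\Phi^i(x))$ the map reduces to $p^{r-i}\varphi^\vee\varphi(\bar x)=M\bar x$, which gives (3). Finally, $Z_i$ has the same degree over $T$ by the source and by the target, so
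\[
 \frac{\deg_eY_i}{\deg(Y_i/T)}=p^{2dr-id}\,\frac{\deg_eX}{\deg(X/T)} .
\]
This ratio is unchanged by constant translations and is multiplied by $n^{2d}$ under $[n]$. So \eqref{eq_distinct} holds, and Proposition~\ref{prop_lifts} is proved.\qed

\section{A Minimal Counterexample Has Few Lifts}\label{sec5}

We now show that the multisections of Proposition~\ref{prop_lifts} cannot exist for large $r$. The parameters are chosen in the following order: first $r$, then a small radius $\rho$, then a large power $N$ of $p$, and last a large and sufficiently divisible integer $m$. Positive constants $c,C$ are independent of all four. Constants in $O_r(\cdot)$ and $\ll_r$ may depend on the $Y_i$ and on $\rho$, but not on $N$ or $m$.

The map $[M]$ has degree at most $\deg(X/T)$ on $\calX_\pp$. So $\deg_e[M]\calX_\pp\geq cM^{2d}$, and Lemma~\ref{lem_atom}(2) gives
\begin{equation}\label{eq_mass}
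 \deg_eY_i\geq cM^{2d}.
\end{equation}
The same lemma gives $\kappa>0$, independent of $r$, such that each neighborhood of $\xi_i$ eventually contains a proportion at least $\kappa$ of the conjugates of the small points of $Y_i$.

\subsection{The Linear System}

Put $k=1+\rk_\ZZ\Lambda$. Shrink $T$ so that $\operatorname{Lie}A$ is free, and fix a basis. Embed $T$ as a closed subvariety of an affine space. For an absolute value $v$ put $\lambda_v(t)=\delta_v+\log^+\|t\|_v$. Here $\delta_v=1$ at a large finite set of places containing the infinite ones, and $\delta_v=0$ otherwise. We also allow absolute values which are trivial on $K$.

After replacing $L$ by a power, embed the fiber power $A^k$ in a projective space, so that $\calO(1)$ is $L^{\boxtimes k}$ twisted by a large multiple of the boundary of $T$. The standard and the canonical metric on $\calO(1)|_{A^k}$ differ by a factor at most $\exp(C\lambda_v)$. If the twist is large enough, every complex curve $\mathcal Z\subseteq A^k$ satisfies
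\begin{equation}\label{eq_curve}
 \deg\mathcal Z\geq\int_{\mathcal Z}\Omega,\qquad\Omega:=\omega+\pi^*\omega_T,
\end{equation}
where $\omega$ is the Betti form of $A^k$ and $\omega_T$ is the Fubini--Study form of $T$. The K\"ahler metric of $\Omega$ is $|db|^2+|dt|^2$.

Next we approximate $e$ by a homomorphism. Since $e$ may be extremely close to rational projectors of larger rank, this needs a gap argument. Given $\theta\geq1$, fix $a'(\theta)\geq1$ with the following property for large $N$: if an integer matrix with $2g$ columns and a vector in its image on $\ZZ^{2g}$ have entries $O_r(N^{\theta+1})$, then the vector has an integer preimage of norm at most $N^{a'(\theta)}$. By linear algebra, $a'(\theta)$ can be taken to depend only on $\theta$, $g$ and $k$. Put
\[
 a(\theta)=a'(\theta)+(2d+1)\bigl(2g\,a'(\theta)+2\theta+5\bigr),
 \qquad\theta_0=1,\quad\theta_{j+1}=a(\theta_j)+k+1 .
\]
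Let $\mathfrak a_j$ be the left ideal of $\Lambda\otimes\QQ$ generated by the $\alpha\in\Lambda$ with
\[
 |\alpha(1-e)|\leq1/N,\qquad|\alpha|\leq N^{\theta_j}.
\]
There is $j<k$ with $\mathfrak a_j=\mathfrak a_{j+1}$. Write $\theta,a',a$ for $\theta_j,a'(\theta_j),a(\theta_j)$, and choose generators $\alpha_2,\dots,\alpha_k$ of $\mathfrak a_j$ satisfying the two inequalities. Dirichlet's theorem gives an integer $Q$ and $\alpha_1\in\Lambda$ with
\[
 N^a\leq Q\leq N^{a+k},\qquad|\alpha_1-Qe|\leq1/N .
\]
Then $\alpha_1\in\mathfrak a_{j+1}=\mathfrak a_j$. So $\alpha_1$ kills the identity component $B$ of $\bigcap_{i\geq2}\ker\alpha_i$. Note that $Q\leq N^{\theta_k}$, where $\theta_k$ does not depend on $r$.

The homomorphism $u=(\alpha_1,\dots,\alpha_k):A\to A^k$ factors through a finite unramified map from $A'=A/B$. Let $g'$ be the relative dimension of $A'$. Let $P$ be the normalization of the projective closure of $u(A)$ in the function field of $A'$, and put
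\[
 \Gamma_m=H^0(P,\calO(m)).
\]
We regard elements of $\Gamma_m$ as sections of $u^*\calO(m)$ on $A$. By construction,
\begin{equation}\label{eq_form}
 N^2\sum\alpha_i^\dagger\alpha_i\leq C(Q^2N^2e+1).
\end{equation}

\subsection{An Upper Bound for Jets}

\begin{lemma}\label{lem_cauchy}
Let $F\in\Gamma_m$ have standard supremum norm at most $1$ at $v$. Suppose that $F|_{A_t}$ vanishes to order at least $j$ at a point $x$. In the fixed basis of $\operatorname{Lie}A$, the coefficients of its $j$-th Taylor term at $x$ have canonical norm at most $\exp(C(m+j)\lambda_v(t))$, multiplied by $Q^j$ if $v$ is archimedean.
\end{lemma}
\begin{proof}
This is Cauchy's inequality, in the form used in \cite{Bost}. The canonical norm of $F$ on $A_t$ is at most $\exp(Cm\lambda_v(t))$. If $v$ is non-archimedean, translate by $x$ the formal group of the semistable model of $A_t$. This is an open unit polydisc on which the bundle has a frame of constant canonical norm, and we expand $F$ there. If $v$ is archimedean, expand $F$ on the ball of radius $1/Q$ in $\operatorname{Lie}A_t$. The curvature of $u^*\calO(m)$ is $O(mQ^2)$, so on this ball there is a frame of norm $\exp(O(m))$. In both cases the fixed basis compares with the integral or Hodge norm up to $\exp(C\lambda_v(t))$.
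\end{proof}

\begin{lemma}\label{lem_upper}
For $1\leq J\leq m$, the sections vanishing to order at least $J$ along $[NM]X$ form a subspace of $\Gamma_m$ of codimension
\[
 n_0\leq CJ^{g'}m^d(QNM)^{2d}.
\]
\end{lemma}
\begin{proof}
Filter $\Gamma_m$ by the order of vanishing. As $F$ is invariant under $B$, its leading term of order $j$ lies in the $j$-th symmetric power of $(\operatorname{Lie}A')^\vee$. So at most $C(j+1)^{g'-1}$ of its coefficients determine it. Apply Lemma~\ref{lem_cauchy} to the absolute values trivial on $K$. It shows that each coefficient is an effective section on $X$ of the $m$-th power of a nef geometric adelic bundle, namely $(NMu)^*L^{\boxtimes k}$ twisted by $C$ times the boundary of $T$. By \eqref{eq_form}, the degree of this bundle is at most $C(QNM)^{2d}$ for large $N$. The Hilbert--Samuel formula concludes the proof.
\end{proof}

\subsection{A Lower Bound for Jets}

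Cover almost all of $T(\CC)$ by disjoint simply connected open sets over which $Y=\bigcup Y_i$ splits into branches, and fix Betti coordinates on each branch. Two distinct branches over the same open set have different jets $\gamma_{2d+1}$ almost everywhere. Otherwise these jets agree identically. Differentiating the equality of the $\gamma_{2d}$ and using Lemma~\ref{lem_jets}, we would find that the branches have the same $d\beta$, contrary to Proposition~\ref{prop_lifts}(4).

Hence there is a compact set $\calK$ in the union of these branches, carrying half of the volume $\int_Y\omega_e^d$, on which $\beta$ and $\gamma_{2d}$ are immersions and $(\pi,\gamma_{2d+1})$ is injective. If $\rho$ is small, compactness gives
\begin{equation}\label{eq_jets}
 \operatorname{dist}(\gamma_{2d+1}(y),\gamma_{2d+1}(y'))\gg_r\operatorname{dist}(y,y')
\end{equation}
for all $y,y'\in\calK$ whose base points are within $2\rho$ of each other. Here we use the metric of $\omega_e$ near $\calK$, and points on different branches are at distance $1$.

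For $y\in\calK$, consider the $\Omega$-ball of radius $\rho$ about $u(Ny)$. Let $\mathbb B(y)\subseteq A'(\CC)$ be the component of its preimage which contains the image of $Ny$. For small $\rho$, independently of $N$, it is identified with a closed analytic subset of the ball.

\begin{lemma}\label{lem_sep}
For large $N$ there is a set $\Sigma\subseteq\calK$ with $\#\Sigma\geq cr(QNM/\rho)^{2d}$ such that the sets $\mathbb B(y)$, $y\in\Sigma$, are disjoint.
\end{lemma}
\begin{proof}
Suppose that $\mathbb B(y)$ meets $\mathbb B(y')$. Then the base points are within $2\rho$, and there is a lattice vector $w\in V$ with
\begin{equation}\label{eq_close}
 \bigl|u\bigl(N(b(y)-b(y'))-w\bigr)\bigr|\leq4\rho .
\end{equation}
For $i\geq2$ the lattice vectors $\alpha_iw$ are $O_r(N^{\theta+1})$. Changing $w$ by a lattice vector of $V_B$, we may assume that $|w|\leq N^{a'}$. The first component of \eqref{eq_close} then gives
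\begin{equation}\label{eq_beta}
 |\beta(y)-\beta(y')-ew/N|\leq\epsilon:=N^{a'}/Q .
\end{equation}
Put $\delta=N^{-\theta-2}$.

\step{Step 1: the case $\operatorname{dist}(y,y')\leq\delta$.} For $i\geq2$, \eqref{eq_close} gives $|\alpha_iw|\leq5\rho$, so $\alpha_iw=0$ if $\rho$ is small. Thus $w\in V_B$, and $\alpha_1w=0$ too. Since $|b(y)-b(y')|\ll_r|\beta(y)-\beta(y')|$, the first component of \eqref{eq_close} yields $\operatorname{dist}(y,y')\leq C\rho/(QN)$.

\step{Step 2: the case $\operatorname{dist}(y,y')>\delta$.} Call $y$ \emph{bad} if such a $y'$ exists. Cover $\calK$ by finitely many small charts. Fix $w$, a chart for $y$ and a chart for $y'$. Let the image of the second chart under $\beta$ be cut out by an analytic submersion $\psi$, and consider $\Psi(y)=\psi(\beta(y)-ew/N)$. Its derivatives of any fixed order are $O_r(1)$.

At a bad point we have $|\Psi|\ll_r\epsilon$ by \eqref{eq_beta}, and $\epsilon$ is much smaller than $\delta$. By \eqref{eq_jets}, some directional derivative of a component of $\Psi$, of order between $1$ and $2d+1$, is $\gg_r\delta$ there. It stays so on a cube of side $\gg_r\delta$. Apply the one-variable sublevel estimate along lines in that direction. The proportion of the cube on which $|\Psi|\ll_r\epsilon$ is then $O_r(\delta^{-2}\epsilon^{1/(2d+1)})$. Summing over cubes, charts and vectors $w$, we see that the bad points have volume
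\[
 \ll_rN^{2ga'}\delta^{-2}\epsilon^{1/(2d+1)}\leq1/N,
\]
by the choice of $a$.

\step{Step 3: counting.} By \eqref{eq_mass}, the points of $\calK$ which are not bad have volume at least $crM^{2d}$. Take for $\Sigma$ a maximal subset of them with mutual distances greater than $C\rho/(QN)$. For large $N$, balls of this radius have volume at most $C(\rho/QN)^{2d}$, which gives the stated cardinality.
\end{proof}

\begin{lemma}\label{lem_lower}
There is a rational number $\tau\asymp\rho^2$ such that, with $I=\tau m$, the sections vanishing to order at least $I$ along every $[N]Y_i$ form a subspace of $\Gamma_m$ of codimension
\[
 n_1\geq cr\,I^{g'}m^d(QNM)^{2d}.
\]
\end{lemma}
\begin{proof}
For small $\rho$, Lelong's inequality shows that a curve of multiplicity $\mu$ at the center of $\mathbb B(y)$ has $\Omega$-area at least $c\rho^2\mu$ in $\mathbb B(y)$. By \eqref{eq_curve} and Lemma~\ref{lem_sep}, the multi-point Seshadri constant of $\calO(1)$ on $P$ at these centers is at least $c\rho^2$; compare \cite[\S\S5.1, 5.3]{Laz}. Choose $\tau$ near half of this bound. Blow up the centers, which are smooth points. Then $\calO(1)$ minus $\tau$ times the exceptional divisor is ample, so by Serre vanishing $\Gamma_m$ surjects onto the jets of order less than $I$ at the centers. These jets span a space of dimension at least $c\,\#\Sigma\cdot I^{d+g'}$, and they vanish on the subspace in question.
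\end{proof}

\subsection{The Product Formula}

\begin{proof}[Proof of Theorem~\ref{thm_real}]
Suppose that the theorem is false, so that the constructions above apply. Put $\kappa'=\kappa/[K:\QQ]$, and fix an integer $\nu$ with $\kappa'(\nu-1)\geq\theta_k+2$. It does not depend on $r$. Put $J=\nu I$; we have $J\leq m$ if $\rho$ is small. Lemmas~\ref{lem_upper} and~\ref{lem_lower} give $n_0/n_1\leq C\nu^g/r$. Fix $r$ so large that
\[
 \nu\,[K:\QQ]\,n_0/n_1\leq1 .
\]

\step{Step 1: the auxiliary section.} The ring $\bigoplus\Gamma_m$ is a finite module over the homogeneous coordinate ring of the projective space. So $\Gamma_m$ is spanned by monomials times finitely many fixed generators. These sections have supremum norms at most $C_v$, where $C_v$ is independent of $m$ and equals $1$ for almost all $v$. Choose $n_1$ of them which are independent modulo the subspace of Lemma~\ref{lem_lower}.

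Consider the lattice of sections of norm at most $C_\pp$ in $\Gamma_m\otimes K_\pp$. Divide it by its multiples of $N^J$ and by its elements of order at least $J$ along $[NM]X$. The quotient has at most $N^{Jn_0[K:\QQ]}\leq N^{In_1}$ elements. By the pigeonhole principle, some nontrivial integer combination $F$ of the chosen sections, with coefficients at most $N^I$, has the form
\[
 F=F_1+F_2,\qquad\operatorname{ord}_{[NM]X}F_1\geq J,\qquad\|F_2\|_\pp\leq C_\pp N^{-J}.
\]
Here $|p|_\pp=1/p$. By independence, $F$ has order $j<I$ along some $[N]Y_i$. Let $\phi$ be a nonzero coefficient of its leading term there, viewed as a section of $(Nu)^*\calO(m)$ on $Y_i$.

\step{Step 2: the estimate at $\xi_i$.} Regard $\xi_i$ as a point $y$ of $Y_i$ over a complete algebraically closed field. Since $\calX\to\calT$ is \'etale, Proposition~\ref{prop_lifts}(3) and Hensel's lemma give a point $x$ of $X$ in the same fiber such that $y-Mx$ reduces to zero. So $y-Mx$ lies in the formal group, and the formal coordinates of $Ny-NMx$ are $O_r(1/N)$.

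Expand $F_1$ and $F_2$ on the residue polydisc centered at $NMx$, in a frame of norm one. The series of $F_1$ starts in degree $J$. Expanding again about $Ny$, we obtain
\begin{equation}\label{eq_small}
 \log\|\phi\|(\xi_i)\leq-(J-I)\log N+O_r(m).
\end{equation}
By continuity, such a bound holds on a neighborhood of $\xi_i$.

\step{Step 3: evaluation at small points.} Let $(y_n)$ be an $e$-small sequence on $Y_i$. It is generic, so $\phi(y_n)\neq0$ for large $n$. By \eqref{eq_form},
\[
 \limsup_n\hh(u(Ny_n))\leq C\limsup_n\hh(y_n)=O_r(1).
\]
By the product formula, the normalized sum of $\log\|\phi(y_n)\|_v$ over all places is therefore at least $-O_r(m)$.

To bound this sum from above, use \eqref{eq_small} at the places where $y_n$ is near $\xi_i$. They have total weight at least $\kappa'$. At all other places use Lemma~\ref{lem_cauchy}. The terms $\lambda_v$ add up to $O_r(1)$, since the sequence has bounded height. We find
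\[
 0\leq I\log N+I\log Q-\kappa'(J-I)\log N+O_r(m)\leq-\tau m\log N+O_r(m).
\]
This is false when $N$ is large.
\end{proof}

\section{From Real Quotients to Subgroup Schemes}\label{sec6}

\begin{proposition}\label{prop_cone}
Let $X$ be generating, admissible and geometrically non-degenerate, and let $\rk e>d$. Then $X$ has no generic sequence with $\hh(ex_n)=o(h(x_n))$.
\end{proposition}
\begin{proof}
Since $d<g$, the variety $X$ is generically finite over $X_0$. Suppose that $\deg_eX=0$, and apply Lemma~\ref{lem_AS} with $W=\ker e$. For the resulting $B$ we have $\frac12\dim V_B'\geq\rk e-(g-g_B)$. So $\dim X_B<\min(d,g-g_B)$, which is excluded. Thus $\deg_eX>0$, and by Lemma~\ref{lem_height} a sequence as in the statement has bounded height. It is then $e$-small, contrary to Theorem~\ref{thm_real}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
If either assertion fails, there is a generic sequence $x_n=y_n+z_n$ with $y_n\in\Afl$ and $\hh(z_n)=o(h(x_n))$. In case (1) it has bounded height. Choose a rational projector $e_n$ of rank greater than $d$ with $e_ny_n=0$. Then $\hh(e_nx_n)\leq\hh(z_n)$. The projectors form a compact set on which the rank is continuous, so we may assume that $e_n\to e$ with $\rk e>d$. Now
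\[
 \hh(ex_n)\leq2\hh(z_n)+2|e-e_n|^2\hh(x_n)=o(h(x_n)).
\]
This contradicts Theorem~\ref{thm_real} in case (1) and Proposition~\ref{prop_cone} in case (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_zhang}]
The family is not isotrivial, because it has a CM fiber and $\Lambda=\ZZ$. So the curve $X=(\sigma_1,\dots,\sigma_n)(S)\subseteq A^n$ is generating, admissible and geometrically non-degenerate. On it, the height is comparable to $h(0_s)$. If the corollary fails, the least eigenvalue of the Gram matrix is $o(h(0_s))$ along an infinite sequence. A limit of unit eigenvectors defines a projector $e\in\mathrm M_n(\RR)$ with $\rk e=g>1$. This contradicts Proposition~\ref{prop_cone}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ribet}]
Suppose that the second alternative fails. By the classification in \cite{GH}, the variety $Z$ is relatively nonspecial in the sense of \cite[Definition 2.1]{ND}, and the closure $X$ of its image in $A$ is generating. We claim that $b|_X$ has generic rank $2g$.

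If not, Lemma~\ref{lem_AS} applied to $X_0$ with $W=0$ shows that $\dim X_B<g-g_B$ for some $B$; we take $B=0$ if $b$ is generically an immersion on $X_0$. Choose such a $B$ of maximal dimension. Then $X_B$ is generating, admissible and geometrically non-degenerate, and it has a generic sequence with $\hh\to0$. This contradicts Proposition~\ref{prop_cone} with $e=1$.

By \cite[Theorem 1.3]{ND}, a relatively nonspecial subvariety of abelian Betti rank $2g$ which has a generic sequence of canonical height tending to zero has dimension at least $g+n$.
\end{proof}

\end{document}
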